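# Matrix Completion without Incoherence, Margin, or Random Sampling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Accurate completion of a low-rank matrix is usually guaranteed only when the entries are sampled at random, with probabilities matched to the row and column spaces. We show that, for predicting entries, quasi-polynomial time is enough to remove these assumptions. Let an adversary present the entries of any bounded $n\times n$ real matrix of fixed rank, in any order. For every fixed $\alpha>0$, a deterministic algorithm predicts all but $n^{1+\alpha}\operatorname{polylog}(n/\epsilon)$ of them to within $\epsilon$, in time $\exp(\operatorname{polylog}(n/\epsilon))$. The same holds for predicting signs from signs alone, with $\epsilon$ as the margin. The number of mistakes is optimal up to $n^\alpha$ and logarithmic factors. We also treat random sampling with arbitrary unknown probabilities, where the bound is linear in the rank and tolerates outliers.

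## I. Introduction

Matrix completion asks for the entries of a matrix $M\in\mathbb R^{n\times n}$ of rank $r\ll n$ when only a few have been seen. Suppose that every entry is revealed independently with probability $p$. Nuclear norm minimization [1] then returns $M$ with high probability once

$$p\gtrsim \frac{\eta(M)\,r\log n}{n},$$

where $\eta(M)$ is the coherence and $\gtrsim$ hides a universal constant. This optimal rate was reached recently [2], [3].

### A. Dispensing with Prior Knowledge

Real data are seldom sampled uniformly, and real matrices need not be incoherent. One response is to bring in knowledge of the row and column spaces. Eftekhari, Yang, and Wakin [4] weight the nuclear norm by estimates of these spaces. Their most general theorem allows unequal probabilities $p_{ij}$. As in [5], however, each $p_{ij}$ must dominate a multiple of the leverage scores of row $i$ and column $j$.

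A recommender system cannot enforce such a condition. Its users decide which entries are seen, and their decisions depend on the matrix and on the past. The feedback may be a single bit. This leads to the following question.

- **Question:** If the rank and a bound on the entries are all we know, can the requested entries be predicted efficiently and to high accuracy from nearly linearly many observations?

Exhaustive search achieves the accuracy, in time exponential in $n$. Convex relaxations are fast, but their guarantees under arbitrary sampling need $n\cdot\operatorname{poly}(1/\epsilon)$ observations for accuracy $\epsilon$. They are vacuous at $\epsilon=1/n$.

We answer the question with a quasi-polynomial algorithm. It keeps a distribution over the latent vector of each row and column, and reweights that distribution until it is spread over all directions. After reweighting, even a tiny prediction error gives a constraint violated by $1/\operatorname{poly}(r)$. To exploit such constraints, the algorithm needs prior information about one low-dimensional subspace at a time. Polylogarithmically many bits suffice, so it can try every possibility.

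### B. Simplified Main Result

Fix $r$ and $\alpha>0$, and let $M$ have rank at most $r$ and entries in $[-1,1]$. In each round an adversary names an entry, the algorithm predicts it, and the entry is revealed. Theorem 2 gives an algorithm whose error exceeds $\epsilon$ in at most

$$n^{1+\alpha}\operatorname{polylog}(n/\epsilon)$$

rounds. For example, it predicts all but $O(n^{1.01})$ entries to within $n^{-100}$, in time $\exp(\operatorname{polylog}n)$.

### C. Arbitrary Sampling Probabilities

Theorem 1 concerns the sampling model of [4], [5] with no condition on the probabilities. It bounds the total sampling probability of the inaccurately recovered entries by $O(rn^{1+\alpha}\log n\log(n/\epsilon))$.

### D. Organization

Section II sets up the two problems, Section III states the results, and Section IV discusses earlier work. Section V develops the shared tools. Sections VI and VII prove the theorems, and the appendices prove the technical lemmas.

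## II. Problem Statement

Throughout, $n\ge16$, $1\le r\le n$, $\epsilon\in(0,1)$, and $\alpha\in(0,1]$ are known. The unknown matrix $M\in[-1,1]^{n\times n}$ has rank at most $r$. An observation of entry $(i,j)$ is a nonempty closed interval $I_{ij}\subseteq\mathbb R$, possibly unbounded. A value is *wrong* for this entry if its distance from $I_{ij}$ exceeds $\epsilon$.

**Example 1.** If $Y_{ij}$ is within $\sigma\ge0$ of $M_{ij}$, take $I_{ij}=[Y_{ij}-\sigma,Y_{ij}+\sigma]$. A value that is not wrong is within $2\sigma+\epsilon$ of $M_{ij}$.

**Example 2.** If only the sign of $M_{ij}$ is seen and $|M_{ij}|\ge2\epsilon$, take $I_{ij}=[2\epsilon,\infty)$ or $(-\infty,-2\epsilon]$. A value that is not wrong has the correct sign.

Running times count operations on real numbers. Elementary functions and symmetric eigendecompositions are treated as exact primitives.

### A. Random Sampling

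Intervals $I_{ij}$ and probabilities $p_{ij}\in[0,1]$ are fixed in advance. They may depend on $M$ and on each other. Each entry is placed in a set $\Omega$ independently with probability $p_{ij}$, and the algorithm sees the intervals on $\Omega$. It does not know the probabilities.

For a set $\mathcal E$ of entries, write $p(\mathcal E)=\sum_{(i,j)\in\mathcal E}p_{ij}$. Define the outliers and the errors of an estimate $X$ by

$$\mathcal O=\{(i,j):M_{ij}\notin I_{ij}\},\qquad \operatorname{Err}(X)=\{(i,j):X_{ij}\text{ is wrong}\}.$$

If $m=\sum p_{ij}$ is the expected sample size, then $p(\operatorname{Err}(X))/m$ is the error probability on a fresh entry drawn in proportion to $p_{ij}$.

### B. Adversarial Order

In each round an adversary names an entry that it has not named before. The algorithm predicts a value and then receives an interval $I_{ij}\ni M_{ij}$. The entries and intervals may depend on $M$ and on all earlier predictions. We count the wrong predictions.

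## III. Main Results

For a sufficiently large universal constant $C$, set

$$\Gamma=\big(\log(n/\epsilon)\big)^{C\log(2r)/\alpha^2}.\tag{1}$$

Logarithms are natural unless a base is shown. The first result is proved in Section VI.

**Theorem 1 (Completion under arbitrary sampling).** *In the model of Section II-A, a deterministic algorithm running in time $e^\Gamma$ returns a matrix $\widehat M$ such that*

$$p\big(\operatorname{Err}(\widehat M)\big)\lesssim r\,n^{1+\alpha}\log n\,\log(n/\epsilon)+r^2\,p(\mathcal O),$$

*except with probability at most $2e^{-n}$.*

The second result, proved in Section VII, involves no randomness.

**Theorem 2 (Completion in adversarial order).** *In the model of Section II-B, a deterministic algorithm with total running time at most $e^\Gamma$ makes at most $\Gamma n^{1+\alpha}$ wrong predictions.*

**Remark 1 (Optimality).** Let the first $r$ rows of $M$ consist of signs and let the other rows vanish. An adversary can force $rn$ wrong predictions. If the signs are random and $p_{ij}=1/2$ on these rows, every estimator has $\mathbb E\,p(\operatorname{Err}(\widehat M))\ge rn/8$. Thus Theorem 1 without outliers, and Theorem 2 for fixed $r$ and $\alpha$, are optimal up to $n^\alpha$ and logarithmic factors.

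**Remark 2 (Sign rank).** Suppose that a sign matrix is given by inner products of integer vectors of fixed dimension with $\operatorname{polylog}n$ bits per coordinate. By Example 2, it can be learned in any order with $n^{1+\alpha}\operatorname{polylog}n$ mistakes in quasi-polynomial time. The margin enters only through its logarithm.

**Remark 3 (Limitations).** The running time is not polynomial, and the algorithms are not meant for practical use. The matrix $\widehat M$ need not have low rank. Nothing is claimed about entries that are never requested, since the data need not determine them. Whether polynomial time suffices remains open.

## IV. Related Work

Kelner et al. [6] remove incoherence and reach high accuracy on 99% of the rows and columns from $rn^{1+o(1)}$ samples. Their algorithm is much faster than ours, but it requires uniformly sampled numerical values. One-bit completion in [7] also uses uniform sampling, and it relies on noise added before quantization.

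For arbitrary distributions, Srebro, Alon, and Jaakkola [8] showed that about $rn$ signs suffice statistically, without an efficient algorithm. Efficient methods use the max-norm or related norms [9]–[11], and their sample bounds are polynomial in the inverse accuracy. Cai and Zhou [10] note the absence of exact recovery guarantees for unspecified nonuniform sampling.

The closest precedents of Theorem 2 are the online algorithms of Hazan, Kale, and Shalev-Shwartz [12] and of Herbster, Pasteris, and Pontil [13]. Their mistake bounds are polynomial in the inverse accuracy or margin. Changing the representation does not remove this dependence, because some matrices of sign rank three have margin $n^{-\Omega(1)}$ in every dimension [14]. Fitting a bounded matrix of constant rank to an adversarial pattern is conditionally hard [15], which is why we allow other predictors.

Our proofs borrow several ideas.

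- The reweighting in Lemma 3 is an approximate Forster transform [16], and the resulting center resembles the location estimator of Kent and Tyler [17]. Forster transforms were used in [18] to learn halfspaces when the points are known. Here both factors are unknown.
- Passing to pieces of a graph with few large eigenvalues, and searching the top eigenspace, comes from work on unique games and $d$-to-1 games [19]–[21]. Lemma 8 uses local-to-global correlation as in [22].
- Lemma 5 combines a density increment, as in [23], with a Lovász–Simonovits argument [24].
- We also use boosting with abstentions [25], Occam's razor [26], matrix Winnow [27], and weighted majority [28].

To our knowledge, the separation property in Lemma 4 and the recursive learner in Section VII are new.

## V. Commons

Call a quantity *moderate* if it is bounded by (1) for some universal $C$. Sums and products of boundedly many moderate quantities are moderate. So is $(r\log(n/\epsilon))^{O(1/\alpha^2)}$, because $r\le(\log n)^{\log r}$. We write $\|\cdot\|$ for the Euclidean and spectral norms and $\|\cdot\|_*$ for the nuclear norm, and set

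$$d=r+1,\qquad D=d+d^2,\qquad \gamma=\frac1{18d^2}.$$

### A. Labels

Regard the rows and columns as $2n$ vertices, and an entry as a pair $\{x,y\}$. There are vectors $u_x\in[-1,1]^r$ with $M_{xy}=\langle u_x,u_y\rangle$. To see this, take a rank factorization $M=UV^*$. Change basis so that a maximal square submatrix of $U$ with the largest absolute determinant becomes the identity. By Cramer's rule the entries of $U$ lie in $[-1,1]$, and $V^*$ consists of rows of $M$. Pad with zeros if necessary.

Let $\tau=1/\lceil6r/\epsilon\rceil$, $\mathcal G=(\tau\mathbb Z\cap[-1,1])^r$, and $q=|\mathcal G|$. Then $\log q\lesssim r\log(n/\epsilon)$. The *label* $z_x$ is a point of $\mathcal G$ nearest to $u_x$.

For $z\in\mathcal G$, put $z^{(0)}=z$. For $1\le k\le r$, obtain $z^{(k)}\in\mathcal G$ by moving coordinate $k$ by $\tau$, downward if it is positive and upward otherwise.

Let $J_{xy}$ be $I_{xy}$ widened by $2\epsilon/3$ on each side. Moving two vectors within $[-1,1]^r$ by at most $\tau$ per coordinate changes their inner product by at most $2r\tau\le\epsilon/3$. Hence $M_{xy}\in I_{xy}$ implies

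$$\langle z_x^{(k)},z_y^{(l)}\rangle\in J_{xy}\qquad\text{for all }0\le k,l\le r.\tag{2}$$

### B. Reweighting

Write $a_k(z)=(1,z^{(k)})\in\mathbb R^d$. The following lemma is proved in Appendix A.

**Lemma 3.** *Given a distribution $\mu$ on $\mathcal G$, one can compute in time $\operatorname{poly}(q)$ an invertible $Q_\mu\in\mathbb R^{d\times d}$ such that the unit vectors $\phi_k(z)=Q_\mu a_k(z)/\|Q_\mu a_k(z)\|$ satisfy*

$$\mathbb E\,\phi_k(z)\phi_k(z)^*\succeq\frac{1}{3d}\,\mathrm{Id}.$$

*Here $z\sim\mu$, and $k$ is independent and uniform on $\{0,\dots,r\}$.*

Define the *center* $c_\mu\in[-1,1]^r$ and the *features* $F_\mu(z)\in\mathbb R^D$ by

$$c_\mu=\frac{\mathbb E\big[z^{(k)}/\|Q_\mu a_k(z)\|\big]}{\mathbb E\big[1/\|Q_\mu a_k(z)\|\big]},\qquad F_\mu(z)=\frac1{\sqrt2\,d}\sum_{k=0}^r\big(\phi_k(z),\ \phi_k(z)\otimes\phi_k(z)\big).$$

Put $\bar F_\mu=\mathbb E_{z\sim\mu}F_\mu(z)$ and $\Delta_\mu(z)=(F_\mu(z)-\bar F_\mu)/2$. The vectors $F_\mu(z)$, $\bar F_\mu$, and $\Delta_\mu(z)$ have norm at most one.

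Our predictions are built from inner products of centers. The next lemma, proved in Appendix B, shows that missing an interval by any amount produces a gap of $\gamma$ in feature space.

**Lemma 4 (Separation).** *Let $\mu,\nu$ be distributions on $\mathcal G$ with $\langle c_\mu,c_\nu\rangle\notin J_{xy}$. From $\mu$, $\nu$, and $J_{xy}$ one can compute $B\in\mathbb R^{D\times D}$ with $\|B\|\le1$ such that*

$$\bar F_\mu^*B\bar F_\nu\le-\gamma,$$

*and such that $F_\mu(z_x)^*BF_\nu(z_y)\ge0$ whenever (2) holds.*

For $\|\theta\|\le1$ and $0<t\le1/2$, the *tilt* of $\mu$ by $\theta$ with step $t$ is

$$\mu'(z)=\mu(z)\big(1+t\langle\theta,\Delta_\mu(z)\rangle\big).$$

This is a distribution, since $\Delta_\mu$ has mean zero. As $\log(1+a)\ge a-a^2$ for $|a|\le1/2$,

$$\log\mu'(z)\ge\log\mu(z)+t\langle\theta,\Delta_\mu(z)\rangle-t^2.\tag{3}$$

### C. Mixing Blocks

Consider nonnegative weights $w_{xy}$ on pairs of distinct vertices. For a vertex set $S$, let $w(S)$ be the total weight of the pairs inside $S$, and let $\deg(x)=\sum_{y\in S}w_{xy}$. When all degrees are positive, define the random walk on $S$, its stationary law, and its densities by

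$$A(x,y)=\frac{w_{xy}}{\deg(x)},\qquad\pi(x)=\frac{\deg(x)}{2w(S)},\qquad h_t(x,y)=\frac{A^t(x,y)}{\pi(y)}.$$

For vector-valued functions on $S$, write $\langle f,g\rangle_\pi=\sum_x\pi(x)\langle f(x),g(x)\rangle$. Appendix C proves that every weighted graph has a heavy block on which the walk spreads quickly.

**Lemma 5 (Mixing block).** *For $\lambda\in(0,1/2]$ there are an even $T\ge2$ and a number $b\ge2$ with*

$$b\lambda^{-T}\le(\log n)^{O(\log(1/\lambda)/\alpha^2)}$$

*such that the following holds. Given weights, not all zero, on a set $\mathcal V$ of at most $2n$ vertices, one can find in time $\operatorname{poly}(n,T)$ a set $S\subseteq\mathcal V$ satisfying*

- *(a) $w(S)\ge(|S|/|\mathcal V|)^{1+\alpha}\,w(\mathcal V)$;*
- *(b) $\pi(x)\ge1/(2|S|)$ for all $x\in S$;*
- *(c) $\sum_y\pi(y)\,(h_T(x,y)-b)_+\le\lambda^T/2$ for all $x\in S$.*

Finally, let $\mathcal B$ be self-adjoint for $\langle\cdot,\cdot\rangle_\pi$ and let $\|f\|_\pi\le1$. Jensen's inequality in an eigenbasis gives

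$$\langle f,\mathcal B^Tf\rangle_\pi\ge\|\mathcal Bf\|_\pi^T.\tag{4}$$

## VI. Analysis for Random Sampling

We first fit most of the weight in one block. We then combine blocks by boosting.

### A. Fitting One Block

Put weights on $\Omega$, and let $S$ be given by Lemma 5 with $\lambda=\gamma/80$. Then $K_1=2\sqrt D\,b\lambda^{-T}$ is moderate. The next lemma is proved in Appendix D.

**Lemma 6 (Short list).** *Let $B_{xy}=B_{yx}^*\in\mathbb R^{D\times D}$ have norm at most one, and set $(\mathcal Bf)(x)=\sum_yA(x,y)B_{xy}f(y)$. One can compute in time $\operatorname{poly}(n,T)$ a list of $2D|S|$ functions $\theta$ from $S$ to the unit ball of $\mathbb R^D$ with the following property. If $f$ maps $S$ to that ball and $\|\mathcal Bf\|_\pi\ge\lambda$, then $\langle\theta,f\rangle_\pi\ge1/K_1$ for some $\theta$ in the list.*

**Lemma 7 (Block fit).** *There is a procedure, whose running time has moderate logarithm, with one of two outcomes. Either it returns points $\hat z_x\in\mathcal G$, $x\in S$, such that $\langle\hat z_x,\hat z_y\rangle$ is wrong on pairs of total weight at most $w(S)/10$. Or it reports correctly that outliers carry more than a $\gamma/20$ fraction of $w(S)$.*

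*Proof.* We search a tree whose nodes are families $(\mu_x)_{x\in S}$ of distributions. At the root they are all uniform. Call a pair of positive weight *missed* if $\langle c_{\mu_x},c_{\mu_y}\rangle\notin J_{xy}$.

If the missed pairs weigh at most $w(S)/10$, round the centers to $\mathcal G$ and return them. Rounding changes each inner product by at most $\epsilon/3$, so this is the first outcome.

Otherwise, take $B_{xy}$ from Lemma 4 for one orientation of each missed pair, and set $B_{yx}=B_{xy}^*$. Set $B_{xy}=0$ on all other pairs. For each $\theta$ in the list of Lemma 6, create a child by tilting every $\mu_x$ by $\theta(x)$ with step $1/(2K_1)$. Search to depth $\lfloor4K_1^2\log q\rfloor$, and report the second outcome if no node succeeds. The logarithm of the running time is moderate.

Suppose that outliers carry at most a $\gamma/20$ fraction of $w(S)$, and consider a node that does not succeed. Set $F(x)=F_{\mu_x}(z_x)$, $\bar F(x)=\bar F_{\mu_x}$, and $f=(F-\bar F)/2$. The quadratic form of $\mathcal B$ is a weighted average over pairs, so Lemma 4 gives

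$$\langle F,\mathcal BF\rangle_\pi\ge-\gamma/20,\qquad\langle\bar F,\mathcal B\bar F\rangle_\pi\le-\gamma/10.$$

Since $\mathcal B$ is self-adjoint, subtraction yields

$$\gamma/20\le\langle F+\bar F,\mathcal B(F-\bar F)\rangle_\pi\le4\|\mathcal Bf\|_\pi.$$

By Lemma 6 and (3), some child increases $\sum_x\pi(x)\log\mu_x(z_x)$ by at least $1/(4K_1^2)$. This sum equals $-\log q$ at the root and is never positive. Hence some node within the search depth succeeds. ∎

### B. Body of the Analysis

Give every entry of $\Omega$ weight $1$ and *charge* $0$. While the total weight is at least $1$, find a block $S$ by Lemma 5 and run Lemma 7 on it.

- If points $\hat z_x$ are returned, record them together with $S$. Double the weight of each entry inside $S$ on which $\langle\hat z_x,\hat z_y\rangle$ is wrong. Halve the weight of the other entries inside $S$.
- Otherwise, raise the charges of the entries inside $S$ in proportion to their weights, until some charge reaches $1$. *Discard* the entries of charge $1$ by setting their weights to zero.

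At the end, let $\widehat M_{xy}$ be the lower median of $\langle\hat z_x,\hat z_y\rangle$ over the recorded blocks that contain $x$ and $y$. Use zero if there is no such block.

*Errors on the sample.* Every entry that is not discarded ends with weight below $1$. So a strict majority of its blocks are not wrong, and neither is their median. In every charging step, outliers receive at least a $\gamma/20$ fraction of the new charge. No charge exceeds $1$, and the number of discarded entries is at most the total charge. Therefore

$$|\operatorname{Err}(\widehat M)\cap\Omega|\le\frac{20}{\gamma}\,|\mathcal O\cap\Omega|.\tag{5}$$

*Description length.* Recording a block multiplies $w(S)$ by at most $0.9\cdot\frac12+0.1\cdot2=0.65$. By Lemma 5(a), it multiplies the total weight by at most $1-0.35|S|/(2n)^{1+\alpha}$. The total weight starts at no more than $n^2$, and it is at least $1$ before the last block. The recorded sizes therefore sum to at most

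$$\Lambda=7(2n)^{1+\alpha}\log n.$$

There are at most $\Lambda+n^2$ iterations, which gives the running time. The record is a string of at most $\Lambda$ symbols, each specifying a vertex, a grid point, and whether a block ends. Thus $\widehat M$ belongs to a fixed class $\mathcal H$ with

$$\log|\mathcal H|\le\Lambda\log(4nq+1)\lesssim rn^{1+\alpha}\log n\,\log(n/\epsilon).\tag{6}$$

*Unseen entries.* For a fixed $X$, independence gives

$$\mathbb E\,2^{-|\operatorname{Err}(X)\cap\Omega|}\le e^{-p(\operatorname{Err}(X))/2},\qquad\mathbb E\,2^{|\mathcal O\cap\Omega|}\le e^{p(\mathcal O)}.$$

Apply Markov's inequality and a union bound. Except with probability $2e^{-n}$, we have $|\mathcal O\cap\Omega|\log2\le p(\mathcal O)+n$ and

$$\tfrac12p(\operatorname{Err}(X))\le|\operatorname{Err}(X)\cap\Omega|\log2+\log|\mathcal H|+n\qquad\text{for all }X\in\mathcal H.$$

Taking $X=\widehat M$ and using (5) and (6) proves Theorem 1. ∎

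## VII. Analysis for Adversarial Order

A *game of size $s$* is a sequence of distinct pairs of distinct vertices, involving at most $s$ vertices, with intervals $J_{xy}$ that satisfy (2) for some labels. The learner numbers the vertices $1,\dots,s$ as they appear, and unused numbers have arbitrary labels. A prediction outside $J_{xy}$ is a *miss*. Every wrong prediction is a miss.

We construct a learner $\mathcal L_s$ for each $s\le2n$ by induction. Games with $s\le1$ have no rounds. All learners are deterministic, so it suffices to analyze a fixed sequence.

The blocks can no longer be read from the sampling pattern, which lies in the future. We read them instead from a matrix of estimated correlations. We first build a learner that receives a short string of hints, and then remove the hints.

Fix the parameters

$$\ell=256/\gamma^2,\qquad W=\lceil\ell\log q\rceil,\qquad N=1+\lceil(128\ell)^2\log q\rceil,$$

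$$P=4\ell N\big(D+\log(2nN)\big),\qquad\delta=(60P)^{-1/\alpha},\qquad L=\lceil2\ell W/\delta\rceil.$$

### A. Covering the Correlated Pairs

For $Y\in\mathbb R^{sD\times sD}$, write $Y_{xy}$ for its $D\times D$ blocks. The following lemma is proved in Appendix E.

**Lemma 8 (Cover).** *There is a moderate $K\ge1$ with the following property. Suppose that $Y\succeq0$, $\|Y\|\le s/K$, and $\operatorname{tr}Y_{xx}\le4$ for all $x$. Then one can compute in time $\operatorname{poly}(n,K)$ a family $\mathcal S$ of vertex sets such that every pair $x\ne y$ with $\|Y_{xy}\|_*>1/\ell$ lies in a member of $\mathcal S$, and*

$$\sum_{S\in\mathcal S}\big((L+1)|S|\big)^{1+\alpha}\le(\delta s)^{1+\alpha}.\tag{7}$$

### B. A Learner with Hints

The learner keeps a distribution $\mu_x$ for each vertex, initially uniform. It has $Ns$ *slots* of $D$ coordinates each. Every vertex occupies its own slot, and it moves to a previously unused slot whenever $\mu_x$ is tilted.

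The learner also keeps a symmetric matrix $\Theta\in\mathbb R^{NsD\times NsD}$, initially zero. Let $Y$ be the principal submatrix of $e^\Theta$ on the occupied slots. Matrices on those slots are extended by zeros when added to $\Theta$. The learner alternates between preparation and epochs.

**Preparation.** Repeat the first applicable step below until neither applies.

1. If $\operatorname{tr}Y_{xx}>4$ for some $x$, subtract from $\Theta$ the projection onto the slot of $x$.
2. Split $Y=Y'+Y''$ spectrally, with $Y'$ carrying the eigenvalues above $s/K$. Since $\operatorname{tr}Y\le4s$, the rank of $Y'$ is at most $4K$. Let $H=\{x:\operatorname{tr}Y'_{xx}>1/\ell\}$. This step applies if $|H|\ge\delta s$. In that case, zero the vectors of $\operatorname{range}(Y')$ outside $H$, and let $\Pi$ project onto the resulting subspace. Read a hint, which has one of two forms.
   - The hint is *no*. Subtract $\Pi$ from $\Theta$.
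   - The hint names a vector $v\in\operatorname{range}(\Pi)$ of norm $\sqrt{|H|}$. For $x\in H$, set $\theta_x=v_x/(8\sqrt\ell)$ if this has norm at most one, and $\theta_x=0$ otherwise. Tilt $\mu_x$ by $\theta_x$ with step $1/(128\ell)$.

The vector $v$ comes from a net of size $e^{O(K^2)}$ that has a member within angle $\pi/3$ of every direction in $\operatorname{range}(\Pi)$. For example, rescale the nonzero vectors whose coordinates in an orthonormal basis are integers of magnitude at most $\lceil4K\rceil$. A learner that runs out of hints or slots predicts zero from then on.

**Epoch.** Freeze $\Theta$ and the $\mu_x$, and apply Lemma 8 to $Y''$. Each $S\in\mathcal S$ starts a *cluster*, served by a fresh copy of $\mathcal L_{(L+1)|S|}$. One more cluster $Z$ starts as $H$ and is served by a fresh copy of $\mathcal L_{\lfloor2\delta s\rfloor}$. Every vertex $y$ also receives a private distribution $\nu_y$, initially uniform.

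If the two vertices of the next pair currently share a cluster, pass the round to the learner of one such cluster.

Otherwise, at least one of the two vertices is outside $Z$. Call one such vertex the *leaf* $x$, and call the other the *hub* $y$. Predict $\langle c_{\mu_x},c_{\nu_y}\rangle$. A miss here is called *direct*, and it triggers three actions.

- Add $y$ to every cluster whose initial set $S\in\mathcal S$ contains $x$.
- If $x$ has now been the leaf of $L$ direct misses in this epoch, add $x$ to $Z$.
- Obtain $B$ from Lemma 4 and append $(x,B)$ to the current *group* of $y$.

A group $g$ is complete when it has $\ell$ members $(x_a,B_a)$. For a complete group, define a vector and a linear map by

$$\theta_g=\frac1\ell\sum_{a=1}^\ell B_a^*\bar F_{\mu_{x_a}},\qquad R_gv=\sum_{a=1}^\ell B_a^*v_{x_a}.$$

Tilt $\nu_y$ by $\theta_g$ with step $\gamma/8$, and start a new group for $y$. The epoch ends when $Ws$ groups are complete. At that point, add

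$$G=\frac1{L\ell}\sum_gR_g^*R_g\tag{8}$$

to $\Theta$ and return to preparation.

The recursive calls are legitimate for every string of hints. An epoch has at most $(Ws+s)\ell\le2\ell Ws$ direct misses. So at most $2\ell Ws/L\le\delta s$ vertices join $Z$, and $|Z|\le2\delta s$. Each vertex is the leaf of at most $L$ direct misses, so the cluster of $S$ has at most $(L+1)|S|$ vertices. By (7), every recursive game has size at most $s/2$.

### C. Existence of Good Hints

For a slot occupied by $x$, put $f_x=\Delta_{\mu_x}(z_x)$. This vector does not change while $x$ occupies the slot. We choose the hint *no* if $\|\Pi f\|^2\le|H|/(4\ell)$. Otherwise, we name a net vector with

$$\langle v,f\rangle\ge\tfrac12\sqrt{|H|}\,\|\Pi f\|\ge\frac{|H|}{4\sqrt\ell}.$$

*The slots suffice.* The blocks of $v$ with norm above $8\sqrt\ell$ contribute at most $\|v\|^2/(8\sqrt\ell)$ to $\langle v,f\rangle$. Hence $\sum_{x\in H}\langle\theta_x,f_x\rangle\ge|H|/(64\ell)$. By (3), a vector hint increases $\sum_x\log\mu_x(z_x)$ by at least $|H|/(128\ell)^2$. The total increase is at most $s\log q$. Therefore at most $Ns$ slots are ever needed, and there are at most $N/\delta$ vector hints.

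*A matrix potential.* Collect the vectors of all slots used in this run into one fixed $f\in\mathbb R^{NsD}$, with zeros in the unused slots. Then $\|f\|^2\le Ns$. Define

$$\Phi=\operatorname{tr}e^\Theta-f^*\Theta f.$$

Initially $\Phi=NsD$. If $t$ is the largest eigenvalue of $\Theta$, then

$$\Phi\ge e^t-\|f\|^2t\ge-Ns\log(Ns).\tag{9}$$

Let $0\preceq G\preceq\mathrm{Id}$ be supported on the occupied slots. Then $e^G\preceq\mathrm{Id}+2G$ and $e^{-G}\preceq\mathrm{Id}-G/2$. The Golden–Thompson inequality $\operatorname{tr}e^{\Theta\pm G}\le\operatorname{tr}(e^\Theta e^{\pm G})$ shows that the change in $\Phi$ is at most

$$\begin{cases}2\operatorname{tr}(YG)-f^*Gf&\text{when }G\text{ is added},\\[2pt] f^*Gf-\tfrac12\operatorname{tr}(YG)&\text{when }G\text{ is subtracted}.\end{cases}\tag{10}$$

In particular, Step 1 decreases $\Phi$. In Step 2, the projection $\Pi$ acts on $\operatorname{range}(Y')$ by zeroing the coordinates outside $H$. So

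$$\operatorname{tr}(Y\Pi)\ge\operatorname{tr}(Y'\Pi)=\sum_{x\in H}\operatorname{tr}Y'_{xx}\ge|H|/\ell.$$

By (10), each *no* decreases $\Phi$ by at least $\delta s/(4\ell)$.

*A complete epoch decreases the potential.* We have $\|R_gv\|^2\le\ell\sum_a\|v_{x_a}\|^2$, and each vertex occurs at most $L$ times as a leaf. Thus the matrix in (8) satisfies $0\preceq G\preceq\mathrm{Id}$. We bound the two terms of (10) in turn.

The leaves of a group are distinct, because no pair is repeated, and they lie outside $H$. No two of them belong to the same $S\in\mathcal S$. Indeed, the hub joins the cluster of $S$ after the first such leaf, so the second pair would be passed to a cluster. For two leaves $x\ne x'$ of a group, it follows that

$$\|Y_{xx'}\|_*\le\sqrt{\operatorname{tr}Y'_{xx}\operatorname{tr}Y'_{x'x'}}+\|Y''_{xx'}\|_*\le2/\ell.$$

Consequently,

$$\operatorname{tr}(R_gYR_g^*)=\sum_{a,a'}\operatorname{tr}\big(B_a^*Y_{x_ax_{a'}}B_{a'}\big)\le4\ell+\ell^2\cdot\frac2\ell=6\ell.\tag{11}$$

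Next, let $y$ be the hub of $g$, and let $\nu$ be its private distribution while $g$ was being filled. Put $\Delta_g=\Delta_\nu(z_y)$. For each member $(x,B)$ of $g$, Lemma 4 gives

$$\gamma\le F_{\mu_x}(z_x)^*BF_\nu(z_y)-\bar F_{\mu_x}^*B\bar F_\nu=2f_x^*BF_\nu(z_y)+2\bar F_{\mu_x}^*B\Delta_g.$$

Averaging over the group, we obtain

$$\frac{\|R_gf\|}{\ell}+\langle\theta_g,\Delta_g\rangle\ge\frac\gamma2.$$

During the epoch, $\sum_y\log\nu_y(z_y)$ has a net increase of at most $s\log q$. Summing (3) over the $Ws$ complete groups therefore gives

$$\frac1{Ws}\sum_g\langle\theta_g,\Delta_g\rangle\le\frac\gamma8+\frac{8\log q}{\gamma W}\le\frac\gamma4.$$

So $\|R_gf\|$ is at least $\ell\gamma/4$ on average. By the Cauchy–Schwarz inequality,

$$\sum_g\|R_gf\|^2\ge Ws\,\frac{\ell^2\gamma^2}{16}=16\ell Ws.\tag{12}$$

By (10)–(12), the epoch decreases $\Phi$ by at least $4Ws/L\ge\delta s/\ell$.

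In view of (9), the complete epochs and the *no* hints together number at most $P/\delta$. Since $N\le P$, this run uses at most $2P/\delta$ hints. It also has at most $2P/\delta$ epochs, including the last incomplete one.

### D. Body of the Analysis

Let $\mathcal N$ be the number of hint strings of length $\lceil2P/\delta\rceil$. Then $\log\mathcal N\lesssim K^2P/\delta$ is moderate.

The learner $\mathcal L_s$ runs one copy of the learner of Section VII-B for each string. Every copy starts with weight $1$, and its weight is halved whenever it misses. The prediction of $\mathcal L_s$ is a weighted median of the predictions of the copies.

When the median misses, copies holding at least half of the weight miss as well. The total weight then shrinks by a factor of at least $4/3$. If the best copy has $m^\star$ misses, $\mathcal L_s$ therefore has at most $3(m^\star+\log_2\mathcal N)$.

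Set $\Gamma_0=6(4P\ell W/\delta+\log_2\mathcal N)$, which is moderate. We claim that $\mathcal L_s$ has at most $\Gamma_0s^{1+\alpha}$ misses. Assume this for smaller sizes. By (7), the number of misses in one epoch is at most

$$\Gamma_0\big[(\delta s)^{1+\alpha}+(2\delta s)^{1+\alpha}\big]+2\ell Ws\le5\Gamma_0(\delta s)^{1+\alpha}+2\ell Ws.$$

The copy with the hints of Section VII-C has at most $2P/\delta$ epochs. Hence the number of misses of $\mathcal L_s$ is at most

$$30P\delta^\alpha\,\Gamma_0s^{1+\alpha}+3\Big(\frac{4P\ell Ws}{\delta}+\log_2\mathcal N\Big)\le\frac{\Gamma_0}2s^{1+\alpha}+\frac{\Gamma_0}2s,$$

which proves the claim.

It remains to bound the running time for arbitrary hints. A game has at most $s^2$ rounds. Step 1 lowers $\operatorname{tr}e^\Theta$ by at least $2$. This trace starts at $NsD$ and rises only at the end of an epoch, by at most $2\operatorname{tr}Y\le8s$. Apart from recursive calls, each copy thus takes time polynomial in $n$, $q$, and $\mathcal N$.

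Start a cluster's learner only when it is first needed. Each of the $\mathcal N$ copies then starts at most $s^2$ learners, all of size at most $s/2$. The total time is $(nq\mathcal N)^{O(\log n)}$, whose logarithm is moderate. Taking $s=2n$ proves Theorem 2. ∎

## Appendix A: Proof of Lemma 3

For invertible $Q$, let

$$\Psi(Q)=d\,\mathbb E\log\|Qa_k(z)\|-\log|\det Q|.$$

For each $z$, the matrix with columns $a_0(z),\dots,a_r(z)$ has determinant $\pm\tau^r$. Hadamard's inequality gives $\Psi(Q)\ge r\log\tau$. Also $\Psi(\mathrm{Id})\le\frac d2\log d$.

Start from $Q=\mathrm{Id}$. If the conclusion fails, choose a unit vector $v$ with $\mathbb E\langle v,\phi_k(z)\rangle^2<1/(3d)$, and replace $Q$ by $(\mathrm{Id}+vv^*)Q$. The change in $\Psi$ is

$$\frac d2\,\mathbb E\log\big(1+3\langle v,\phi_k(z)\rangle^2\big)-\log2\le\frac12-\log2<-\frac16.$$

The process stops after $O(d\log(d/\tau))$ steps. ∎

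## Appendix B: Proof of Lemma 4

There are a sign and an endpoint $t_0$ of $J_{xy}$ such that $\psi(t)=\pm(t-t_0)$ is nonnegative on $J_{xy}$ and negative at $\langle c_\mu,c_\nu\rangle$. With the same sign, put $E_0=\pm\operatorname{diag}(-t_0,1,\dots,1)$, so that $\psi(\langle u,v\rangle)=(1,u)^*E_0(1,v)$.

Let $E$ be the positive multiple of $(Q_\mu^*)^{-1}E_0Q_\nu^{-1}$ with $\|E\|_F=1$, and set

$$B=\operatorname{diag}(E,\,-E\otimes E).$$

Then $\|B\|\le1$. Write $\phi$ and $\phi'$ for the unit vectors of Lemma 3 attached to $\mu$ and $\nu$. For $z,z'\in\mathcal G$, the number $g_{kl}=\phi_k(z)^*E\phi'_l(z')$ lies in $[-1,1]$ and has the sign of $\psi(\langle z^{(k)},z'^{(l)}\rangle)$. Moreover,

$$F_\mu(z)^*BF_\nu(z')=\frac1{2d^2}\sum_{k,l}\big(g_{kl}-g_{kl}^2\big).\tag{13}$$

If (2) holds and $(z,z')=(z_x,z_y)$, then every $g_{kl}$ lies in $[0,1]$. So (13) is nonnegative.

Now average (13) over independent $z\sim\mu$ and $z'\sim\nu$, regarding $k,l$ as uniform. The vectors $\mathbb E\phi$ and $\mathbb E\phi'$ are positive multiples of $Q_\mu(1,c_\mu)$ and $Q_\nu(1,c_\nu)$. Hence $\mathbb Eg_{kl}<0$. Let $\Sigma,\Sigma'$ be the second moment matrices of $\phi,\phi'$. Lemma 3 gives

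$$\mathbb Eg_{kl}^2=\operatorname{tr}(E^*\Sigma E\Sigma')\ge\frac1{9d^2}.$$

Therefore $\bar F_\mu^*B\bar F_\nu\le-1/(18d^2)$. ∎

## Appendix C: Proof of Lemma 5

Let $T$ be the least even integer with $(1+\alpha/2)^T\ge\log_2(4n)$. Set

$$b=(32T\lambda^{-T})^{2/\alpha},\qquad b_t=b^{(1+\alpha/2)^{T-t}}.$$

Then $T\lesssim\alpha^{-1}\log\log n$, which gives the bound on $b\lambda^{-T}$. Also $b_0\ge4n$ and $b_T=b$.

Call $w(S)/|S|^{1+\alpha}$ the *density* of $S$. Starting from $S=\mathcal V$, test the sets $S\setminus\{x\}$. When all degrees are positive, also test

$$U_{x,t}=\{y\in S:\max(h_t(x,y),h_{t+1}(x,y))>b_{t+1}\},\qquad x\in S,\ 0\le t<T.$$

If a nonempty proper test set has at least the density of $S$, replace $S$ by it and repeat. There are at most $2n$ replacements. The density never decreases, which proves (a).

For the final $S$, the failure of the test $S\setminus\{x\}$ gives $w(S)-\deg(x)\le w(S)(1-1/|S|)$. This proves (b).

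Fix $x$ and $t$, and write $h_t=h_t(x,\cdot)$ and $U=U_{x,t}$. Each $h_t$ has mean one under $\pi$, so $\pi(U)\le2/b_{t+1}$. By the stopping rule and (b),

$$\langle1_U,A1_U\rangle_\pi=\frac{w(U)}{w(S)}\le\Big(\frac{|U|}{|S|}\Big)^{1+\alpha}\le16\,b_{t+1}^{-1-\alpha}.$$

Pointwise, $h_t\le b_{t+1}+b_t1_U+(h_t-b_t)_+$. Apply $A$, using $h_{t+1}=Ah_t$, and integrate over $\{h_{t+1}>b_{t+1}\}\subseteq U$. Since $b_t=b_{t+1}^{1+\alpha/2}$ and $b_{t+1}\ge b$, we obtain

$$\mathbb E_\pi(h_{t+1}-b_{t+1})_+\le\mathbb E_\pi(h_t-b_t)_++16\,b^{-\alpha/2}.$$

By (b), $h_0\le4n\le b_0$. Summing over $t$ gives $\mathbb E_\pi(h_T-b)_+\le16Tb^{-\alpha/2}=\lambda^T/2$, which is (c). ∎

## Appendix D: Proof of Lemma 6

Write $(\mathcal B^Tf)(x)=\sum_y\pi(y)E(x,y)f(y)$. Expanding over walks of length $T$ shows that $\|E(x,y)\|\le h_T(x,y)$. Let $E'(x,y)$ be $E(x,y)$, scaled down to norm $b$ whenever its norm exceeds $b$. Then $\|E(x,y)-E'(x,y)\|\le(h_T(x,y)-b)_+$.

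With $e_i$ denoting the coordinate vectors, the list consists of the functions

$$\theta(y)=\pm E'(x,y)^*e_i/b,\qquad x\in S,\ 1\le i\le D.$$

If $\|\mathcal Bf\|_\pi\ge\lambda$, then (4) gives a vertex $x$ with $\|(\mathcal B^Tf)(x)\|\ge\lambda^T$. By Lemma 5(c),

$$\Big\|\sum_y\pi(y)E'(x,y)f(y)\Big\|\ge\lambda^T/2.$$

Some coordinate of this vector has magnitude at least $\lambda^T/(2\sqrt D)$. The corresponding $\theta$ satisfies $\langle\theta,f\rangle_\pi\ge1/K_1$. ∎

## Appendix E: Proof of Lemma 8

Take $b$ and $T$ from Lemma 5 with $\lambda=1/(32D\ell^2)$ and with $\alpha/2$ in place of $\alpha$. Put $\beta=\delta/(L+1)$ and

$$K=b\lambda^{-T}\big(3\beta^{-2}\log(2n)\big)^{4/\alpha}.$$

This is moderate, because $1/\beta\le(r\log(n/\epsilon))^{O(1/\alpha)}$.

Factor $Y_{xy}=E_x^*E_y$ and set $\zeta_x=E_xE_x^*/4$. In the Frobenius inner product, each $\zeta_x$ has norm at most one, and

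$$\kappa(x,y):=\langle\zeta_x,\zeta_y\rangle=\frac{\|Y_{xy}\|_F^2}{16}\in[0,1],\qquad\sum_{x,y}\kappa(x,y)=\frac{\operatorname{tr}Y^2}{16}\le\frac{s^2}K.$$

Every pair that must be covered has $\kappa(x,y)\ge2\lambda$.

Give weight one to the required pairs that are still uncovered. Apply Lemma 5, add the resulting block $S$ to $\mathcal S$, and repeat until no such pair remains. By Lemma 5(a), each block covers at least a fraction $(|S|/s)^{1+\alpha/2}$ of the remaining pairs. Hence

$$\sum_{S\in\mathcal S}(|S|/s)^{1+\alpha/2}\le1+\log(s^2)\le3\log(2n).\tag{14}$$

We now show that every block is small. On $S$, let $g(x)=1/(2|S|\pi(x))$. By Lemma 5(b) we have $g\le1$, and the mean of $g$ under $\pi$ is $1/2$. Every edge of the walk has $\kappa\ge2\lambda$. So the function $u(x)=g(x)\zeta_x$ satisfies $\langle u,A\zeta\rangle_\pi\ge\lambda$. As $A$ is self-adjoint, $\|Au\|_\pi\ge\lambda$. By (4) and Lemma 5(c),

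$$\lambda^T\le\sum_{x,y\in S}\pi(x)\pi(y)\,h_T(x,y)\,g(x)g(y)\,\kappa(x,y)\le\frac b{4|S|^2}\cdot\frac{s^2}K+\frac{\lambda^T}2.$$

Thus $(|S|/s)^2\le b\lambda^{-T}/K$, that is, $(|S|/s)^{\alpha/2}\le\beta^2/(3\log(2n))$. Together with (14), this gives

$$\sum_{S\in\mathcal S}(|S|/s)^{1+\alpha}\le\beta^2\le\beta^{1+\alpha},$$

which is (7). ∎
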